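\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cla}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{jsc}{Jaeger--Swart conjecture}

\newcommand{\col}{\operatorname{col}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}

\begin{document}
\title{Exponentially many 3-edge-colourings in cubic expanders of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cubic graph with a fixed two-sided spectral gap and
sufficiently large girth is $3$-edge-colourable. This is the case of the
Jaeger--Swart conjecture that concerns such expanders. As the girth grows, the
number of $3$-edge-colourings of such a graph on $n$ vertices is
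$(4/3+o(1))^{n/2}$, and each of its perfect matchings becomes a colour class
after a change of $o(n)$ edges.
\end{abstract}
\maketitle

\section{Introduction}

For a cubic graph $G$ on $n$ vertices, write $m(G)$ for the number of perfect
matchings and $\col(G)$ for the number of proper $3$-edge-colourings. Esperet,
Kardo\v{s}, King, Kr\'al' and Norine~\cite{EKKKN} proved the conjecture of
Lov\'asz and Plummer that $m(G)$ is exponential in $n$ when $G$ is bridgeless.
Their theorem does not say whether three of these matchings partition the edge
set. Sometimes no three do, and then we call $G$ a \emph{snark}. The main open
problems on perfect matchings in cubic graphs, such as the Berge--Fulkerson and
Fan--Raspaud conjectures (see~\cite{Zerafa}), are trivial for all other graphs.

Every known snark has a small edge-cut separating two cycles. In 1980, Jaeger
and Swart~\cite{JS} proposed that this is unavoidable.

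\begin{jsc}
Every cyclically $7$-edge-connected cubic graph is $3$-edge-colourable.
\end{jsc}

The conjecture is open even if $7$ is replaced by an arbitrary constant. Jaeger
and Swart also conjectured that large girth alone is enough, but
Kochol~\cite{Kochol} disproved this. Large girth does give an approximate
colouring: Kaiser, Kr\'al' and \v{S}krekovski~\cite{KKS} showed that it forces
the circular chromatic index of a cubic bridgeless graph to be close to $3$.

Exact results are known for bipartite graphs and for random graphs. In the
bipartite case, the method of Voorhoeve~\cite{Voorhoeve} and
Schrijver~\cite{Schrijver} gives $\col(G)\ge(4/3)^{n/2}$. Random cubic graphs
are Hamiltonian~\cite{RW}, and their number of colourings has this same growth
rate~\cite{MRRW}. For deterministic expanders, Ferber and Jain~\cite{FJ} found
$1$-factorizations, and Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and
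Sudakov~\cite{DMMPS} found Hamilton cycles. Both theorems require a large
degree. To our knowledge, it was not known whether cubic Ramanujan graphs of
large girth can be snarks.

We show that they cannot, and that any fixed spectral gap suffices. For
$0<\eps\le1$, call a cubic graph an \emph{$\eps$-expander} if all its adjacency
eigenvalues except the largest lie in $[-3+\eps,3-\eps]$.

\begin{thm}\label{t:count}
For all $\eps>0$ and $0<\theta<1/3$ there is $g$ such that every cubic
$\eps$-expander $G$ with $n$ vertices and girth at least $g$ satisfies
$$(\tfrac43-\theta)^{n/2}\le\col(G)\le(\tfrac43+\theta)^{n/2}.$$
In particular, $G$ is $3$-edge-colourable.
\end{thm}

Most of the work goes into the following statement, from which
Theorem~\ref{t:count} is deduced in Section~\ref{s:count}.

\begin{thm}\label{t:main}
For all $\eps,\theta>0$ there is $g$ with the following property. Let $G$ be a
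cubic $\eps$-expander with $n$ vertices and girth at least $g$, and let $M$ be
any perfect matching of $G$. Then $G$ has a $3$-edge-colouring in which one
colour class differs from $M$ in at most $\theta n$ edges.
\end{thm}

Neither hypothesis can be removed. Kochol's snarks have arbitrarily large girth.
In the other direction, replacing one vertex of an expander by the Petersen
graph minus a vertex gives a snark that is still an expander.

In an $\eps$-expander, every set $S$ of at most $n/2$ vertices has at least
$\eps|S|/2$ edges leaving it. If the girth is $g$, the cyclic edge-connectivity
is therefore at least $\eps g/2$. So the existence of a colouring in
Theorem~\ref{t:count} is a special case of the Jaeger--Swart conjecture. We do
not prove the full conjecture.

\subsection{Definitions and notation}

Until Section~\ref{s:count}, fix $G$ and $M$ as in Theorem~\ref{t:main}, and let
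$F=E(G)\setminus M$. We write $v^*$ for the partner of $v$ in $M$. Orient each
cycle of $F$, let $\vp(v)$ be the successor of $v$, and put $v^-=\vp^{-1}(v)$.
For a vertex set or subgraph $S$, let $B_t(S)$ be the set of vertices at
distance at most $t$ from $S$. Note that $|B_t(v)|\le3\cdot2^t$.

A path is \emph{alternating} if its edges lie alternately in $M$ and $F$. A
\emph{route with $j$ steps} is an alternating path with $2j+1$ edges whose first
and last edges are in $M$. The reverse of a route is a route. Define a random
walk from $v$ by letting $X_0=v$ and choosing $X_{i+1}$ uniformly among the two
$F$-neighbours of $X_i^*$. Its transition matrix $P$ is doubly stochastic, and
$X_0X_0^*\cdots X_jX_j^*$ is a uniformly random route with $j$ steps, as long as
$2j+1$ is less than the girth. Put
$$p_j(v,S)=\Pr\bigl[\{X_j,X_j^*\}\cap S\ne\emptyset\bigr].$$

A subgraph $X$ is \emph{$\rho$-convex} if it contains every path of length at
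most $\rho$ whose ends are in $X$. An edge \emph{leaves} $X$ if exactly one of
its ends is in $X$.

We use the Lov\'asz Local Lemma (see~\cite{AS}) for events determined by
independent random variables. The symmetric form says that, with positive
probability, none of the events occurs if each has probability at most $p$ and
shares variables with at most $1/(4p)$ others. We also use the following form.

\begin{lem}\label{l:lll}
Let $|E|$ denote the number of variables on which the event $E$ depends. Suppose
that for each variable, the sum of $1.1^{|E|}\Pr(E)$ over the events depending
on it is at most $1/20$. Then with positive probability none of the events
occurs.
\end{lem}
\begin{proof}
Put $x_E=1.1^{|E|}\Pr(E)$. The product of $1-x_{E'}$ over the events $E'$ sharing
a variable with $E$ is at least $0.95^{|E|}\ge1.1^{-|E|}$. Hence the general
Local Lemma applies.
\end{proof}

\subsection{Constants}

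Let $d$ be an integer, sufficiently large in terms of $\eps$ and $\theta$. We
work at three \emph{levels} $k=1,2,3$, with parameters
$$c_1=1000d,\quad \rho_k=10^5c_k,\quad D_k=1000\rho_k,\quad
\ell_k=2\lceil50D_k/\eps\rceil,\quad c_{k+1}=100\ell_k.$$
The index is omitted when the level is clear. All these parameters are $O(d)$,
where implied constants depend only on $\eps$. In particular $3\ell_3\le d^2$,
and any polynomial in them is negligible compared with $2^d$.

Finally let $L=2^{70\ell_3}$ and $g=1000L$. Every ball of radius $100L$ induces a
tree, and all arguments ``by girth'' take place inside such a ball. For example,
if $\rho\le L$ and any two vertices of a subgraph $X$ at distance at most $\rho$
in $G$ are joined in $X$ by a path of length at most $L$, then $X$ is
$\rho$-convex.

\section{The proof of Theorem~\ref{t:main}}

This section proves Theorem~\ref{t:main} assuming two probabilistic lemmas,
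which are proved in Sections~\ref{s:network} and~\ref{s:colour}.

We look for a colouring of the vertices with colours $A$ and $B$, together with a
$2$-factor all of whose edges are bichromatic. It is easy to colour $F$ with very
few monochromatic edges. One would like to delete these and repair the degrees
along properly coloured alternating paths. For a random colouring, however, such
a path has two continuations at each step and each is available with probability
$1/2$. The paths are critical, and cannot be relied on to go far.

We therefore set aside a sparse expanding network of alternating paths and
colour it in advance. Two further networks are used to modify $F$ so that this
precolouring extends to a union of even cycles. On the remaining cycles, each
monochromatic edge only needs a path of bounded length to the network. It has so
many possible positions that one of them works. Reserving a flexible structure
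is the idea of the absorbing method~\cite{RRS}, and we certify expansion by
applying the Local Lemma to connected sets, as Frieze and Molloy~\cite{FM} did.

We begin with two consequences of large girth.

\begin{lem}\label{l:hit}
Let $a\le L$. If every ball of radius $2a+1$ contains at most $\Lambda$ vertices
of $S$, then $p_j(v,S)\le\Lambda2^{-\min(j,a)}$ for all $v$ and $j$.
\end{lem}
\begin{proof}
For $j\le a$, the $2^j$ routes from $v$ with $j$ steps end in distinct edges of
$M$ inside $B_{2a+1}(v)$. For $j>a$, condition on $X_{j-a}$.
\end{proof}

\begin{lem}\label{l:escape}
Let $X$ be $\rho$-convex, where $\rho\le L$ is a positive multiple of $20$, and
let $t\le\rho/10$. Let $Q$ be a path with $\rho/2$ edges, every subpath of which
that lies in $X$ has at most $\rho/10$ edges. Then $Q$ has a subpath with
$\rho/20$ edges that avoids $B_t(X)$.
\end{lem}
\begin{proof}
We may assume that $Q$ meets $B_t(X)$. Let $q,q'$ be its first and last vertices
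there, and let $x,x'$ be nearest vertices of $X$ to them. The distance from $x$
to $x'$ is at most $2t+\rho/2\le\rho$, so the path between them lies in $X$. By
girth, $Q[q,q']$ is covered by the shortest paths from $q$ to $x$, from $x$ to
$x'$ and from $x'$ to $q'$. Thus it has at most $2t+\rho/10\le3\rho/10$ edges.
One of the two remaining parts of $Q$ has at least $\rho/10$ edges, and contains
the required subpath.
\end{proof}

\subsection{Networks}

An \emph{obstacle} of level $k$ is a pair $Z\subseteq Z^+$ of vertex sets such
that
\begin{itemize}
\item[(O1)] $p_j(v,B_5(Z^+))\le1/100$ for all $v$ and all $j\ge\ell$;
\item[(O2)] $\sum_{j\le d^2}p_j(v,Z)\le1/100$ for all $v\notin Z^+$.
\end{itemize}

A \emph{network} of level $k$ consists of a nonempty set $H$ of vertices, called
\emph{hubs}, and a family of routes, called \emph{links}. Each link has between
$\ell$ and $3\ell$ steps and goes from a hub $h$ to $h'^-$ for another hub $h'$.
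We say that it is \emph{incident} with $h$ and $h'$, and we regard it as an arc
$h\to h'$ of a digraph on $H$. The edge $h^-h$ is the \emph{hub edge} of $h$. We
write $N$ for the network, and also for the union of its links and hub edges. We
require the following.
\begin{itemize}
\item[(N1)] Distinct hubs are at distance more than $D$. Both ends of each hub
edge are ends of links. A link is at distance more than $10\rho$ from every hub
not incident with it. Links with no common hub are at distance more than $\rho$.
Two links with a common end do not begin there with the same route of $d$ steps.
\item[(N2)] In the digraph on $H$, every $X\subseteq H$ with $|X|\le|H|/2$ has at
least $|X|/4$ out-neighbours, and at least $|X|/4$ in-neighbours, outside $X$.
\end{itemize}
The network is \emph{adapted} to the obstacle $(Z,Z^+)$ if $N$ avoids $Z$ and
\begin{itemize}
\item[(N3)] for every $v\notin Z^+\cup B_{100c}(N)$ and $i\in\{-4,-1,0,3\}$ there
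are five distinct hubs $h$, each with a route from $v$ to $\vp^i(h)$ that has
between $\ell$ and $3\ell$ steps, avoids $Z$, and is at distance more than $c$
from all other hub edges and from all links not incident with $h$.
\end{itemize}

The first of the two postponed lemmas is the following. It is the only step in
the proof of Theorem~\ref{t:main} that uses the spectral gap.

\begin{lem}\label{l:network}
For every obstacle of level $k$ there is a network of level $k$ adapted to it.
\end{lem}

\begin{lem}\label{l:basic}
Every network $N$ has the following properties.
\begin{enumerate}
\item $N$ is $\rho$-convex, has minimum degree at least two, and contains the
edge of $M$ at each of its vertices. It has a proper $2$-colouring in which every
hub $h$ has colour $A$ and $h^-$ has colour $B$. The edges $h\vp(h)$ and
$h^-\vp^{-2}(h)$ leave $N$. Every path in $N$ consisting of edges of $F$ has
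fewer than $10d$ edges.
\item Let $c\le t\le\rho/100$. Then $p_j(v,B_{4t+5}(N))\le2^{-d}$ for all $v$ and
all $j\ge\rho$, and $\sum_{j\le d^2}p_j(v,B_t(N))\le2^{-d}$ for all
$v\notin B_{4t}(N)$.
\item Let $S_1,\dots,S_r,T_1,\dots,T_r$ be pairwise disjoint sets of five hubs.
Then the digraph on $H$ has $r$ vertex-disjoint directed paths, one starting in
each $S_i$ and one ending in each $T_j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Two vertices of $N$ at distance at most $\rho$ lie on links with a common
hub. They are joined in $N$ by a path of length at most $13\ell$, so $N$ is
$\rho$-convex.

Two links that use opposite ends of a hub edge form a path together with that
edge, and so are disjoint. Hence two links that meet have a common end, and their
intersection is a segment of length at most $2d$ at that end. Colouring every
link alternately, starting with $A$, is therefore consistent. It also follows
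that the ends of a hub edge have degree two in $N$. Finally, a vertex with two
edges of $F$ in $N$ lies on two links, so it is within distance $2d+1$ of a hub.
This bounds the length of the paths in $F\cap N$.

(2) The links meeting a ball of radius $\rho/2$ pairwise have common hubs, and
each hub is incident with at most $2^{d+1}$ links. So the ball meets at most
$2^{d+2}$ links and contains at most $2^{2d}$ vertices of $N$. By
Lemma~\ref{l:hit} with $a=\rho/5$, for $s\le\rho/20$ we have
$$p_j(v,B_s(N))\le3\cdot2^{s+2d-\min(j,\rho/5)}.$$
Taking $s=4t+5$ gives the first bound. For the second, take $s=t$ and note that
only terms with $2j+1>3t$ are nonzero. Each is at most $3\cdot2^{2d-0.4t}$, and
$t\ge1000d$.

(3) Add vertices $s_i$ with arcs to $S_i$, and vertices $t_j$ with arcs from
$T_j$. If the paths do not exist, then by Menger's theorem fewer than $r$
vertices separate the $s_i$ from the $t_j$. Let $S$ be the set of hubs among
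them, and delete the separator. More than $|S|$ of the $s_i$ remain, and more
than $|S|$ of the $t_j$. The hubs reachable from the former are disjoint from the
hubs that can reach the latter. By symmetry, assume that the first set $X$ has at
most $|H|/2$ elements. Then $|X|>5|S|-|S|=4|S|$, and all out-neighbours of $X$
outside $X$ lie in $S$. This contradicts (N2).
\end{proof}

\subsection{Modifying the 2-factor}

A network can be used to pair up the edges leaving any much sparser subgraph.

\begin{lem}\label{l:pair}
Let $N$ be a network adapted to $(Z,Z^+)$. Let $X$ be a $20\ell$-convex subgraph
of minimum degree at least two that contains the edge of $M$ at each of its
vertices and avoids $B_{200c}(N)\cup B_1(Z^+)$. Suppose the edges leaving $X$ are
split into two classes of equal size. Then there is a family $\calP$ of
alternating paths with these properties.
\begin{enumerate}
\item Each path begins with an edge of the first class and ends with an edge of
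the second. Every edge leaving $X$ is on exactly one path. The interiors of the
paths are pairwise disjoint and avoid $X$ and $Z$.
\item The union $X'$ of $X$ and the paths is $c$-convex.
\item Every vertex of $X'$ is in $N$, or is joined to $X$ by a path in $X'$ of
length at most $7\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $xv$ leave $X$, with $x\in X$. Then $xv\in F$, and (N3) applies to $v$. Take
five routes from $v$, with $i=-1$ if $xv$ is in the first class and $i=0$
otherwise. The edge $xv$ followed by one of these routes is a \emph{connector}.
It has length at most $7\ell$, so by convexity it meets $X$ only in $x$.

Suppose that vertices $y,y'$ of connectors with different first edges $xv,x'v'$
are at distance at most $\ell$. Then the path from $x$ to $x'$ lies in $X$. By
girth, the shortest path from $y$ to $y'$ goes back along the first connector to
$x$, through $X$ to $x'$, and out along the second connector. Consequently such
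connectors are disjoint and lead to different hubs.

Each edge leaving $X$ now has a set of five hubs, and these sets are disjoint.
Apply Lemma~\ref{l:basic}(3). Replace each resulting path $h_0\to\dots\to h_q$ by
the connector to $h_0^-$, then the hub edges and links of the path in order, then
the reversed connector to $h_q$. These alternating walks form $\calP$.

Consider two different pieces among $X$ and the connectors, links and hub edges
that were used, and suppose they are at distance at most $c$. By (N1), (N3) and
the hypothesis on $X$, there are only two possibilities.
\begin{itemize}
\item Each of them is $X$ or a connector. Then, as above, nearby vertices on them
are joined by a short path in $X'$.
\item They belong to the same member of $\calP$ and meet the same hub edge. Then
they lie on an alternating subwalk of length at most $14\ell$, which is a path by
girth.
\end{itemize}
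This proves the disjointness in (1), and also (2). The remaining assertions are
immediate from the construction.
\end{proof}

We now fix three networks by Lemma~\ref{l:network}. Let $N_1$ be adapted to
$(\emptyset,\emptyset)$, and let $N_2$ and $N_3$ be adapted to $(Z_2,Z_2^+)$ and
$(Z_3,Z_3^+)$, where
\begin{align*}
Z_2&=B_{200c_1}(N_1), & Z_2^+&=B_{800c_1}(N_1),\\
Z_3&=B_{1000c_1}(N_1)\cup B_{1000c_2}(N_2), &
Z_3^+&=B_{4000c_1}(N_1)\cup B_{4000c_2}(N_2).
\end{align*}
These are obstacles by Lemma~\ref{l:basic}(2).

Colour $N_3$ as in Lemma~\ref{l:basic}(1). Since $M$ matches its two colour
classes, they have the same size, and so equally many edges leave $N_3$ from each
class. Apply Lemma~\ref{l:pair} with $N=N_2$, $X=N_3$ and this partition of the
leaving edges. We obtain a family $\calP$. Let $Y$ be the union of $N_3$ and
$\calP$. Each path of $\calP$ has odd length and joins vertices of different
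colours, so \emph{the colouring of $N_3$ extends to a proper colouring of $Y$}.

The graph $Y$ is $c_2$-convex and avoids $Z_2$. The edges leaving it are in $F$,
so their number is even, and there is exactly one at each interior vertex of each
path of $\calP$. Split them into two equal classes and apply Lemma~\ref{l:pair}
with $N=N_1$ and $X=Y$. We obtain a family $\calQ$. Let $W$ be the union of $Y$
and $\calQ$. It is $c_1$-convex. By Lemma~\ref{l:pair}(3), used twice,
\begin{equation}\label{e:W}
\text{every vertex of $W$ is in $Z_3$ or is joined in $W$ to $N_3$ by a path of
length at most $c_3$.}
\end{equation}

Define $F'$ from $F$ by adding the edges of $M$ on the paths of $\calP$ and
$\calQ$, and deleting the edges of $F$ on the paths of $\calQ$. Each interior
vertex of one of these paths gains one edge and loses one, and no other vertex is
affected. Thus $F'$ is a $2$-factor. Let $M'=E(G)\setminus F'$.

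Both edges of $F'$ at a vertex of $Y$ belong to $Y$. Hence $V(Y)$ is a union of
properly coloured cycles of $F'$. We call the other cycles of $F'$ \emph{free}.
On $N_3$, and at every vertex outside $W$, the $2$-factors $F$ and $F'$ agree.

\subsection{Entrances}

From here to the end of this section, hubs and links are those of $N_3$, and
$\ell=\ell_3$. Call a vertex \emph{open} if it is not in
$Z_3^+\cup B_{100c_3}(N_3)$. By \eqref{e:W}, open vertices are outside $W$.

\begin{lem}\label{l:open}
Every path with $\ell$ edges on a free cycle contains three consecutive open
vertices.
\end{lem}
\begin{proof}
The edges of free cycles that lie in $W$ are edges of $M$, so no two of them are
consecutive. Apply Lemma~\ref{l:escape} to $W$ with $t=0$. It shows that every
path with $c_1/2$ edges on a free cycle has a subpath with $50d$ edges that
avoids $W$. These edges are in $F$. By Lemma~\ref{l:basic}(1), no path with
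$c_1/2$ edges on a free cycle lies in $N_1$, $N_2$ or $N_3$.

We can therefore apply Lemma~\ref{l:escape} three more times, to nested subpaths:
to $N_3$ with $t=100c_3$, then to $N_2$ with $t=4000c_2$, then to $N_1$ with
$t=4000c_1$. The last subpath has $\rho_1/20$ edges and all its vertices are
open.
\end{proof}

Let $x$ be open. Take the five routes from $x$ given by (N3) with $i=3$, and
extend the route ending at $\vp^3(h)$ through $\vp^2(h)$ and $\vp(h)$ to $h$.
These are the five \emph{$A$-entrances} from $x$. Likewise take the five routes
with $i=-4$ and extend them through $\vp^{-3}(h)$ and $\vp^{-2}(h)$ to $h^-$.
These are the \emph{$B$-entrances}. For $\kappa\in\{A,B\}$, a $\kappa$-entrance
has even length, at most $6\ell+4$, and its last vertex has colour $\kappa$.

\begin{lem}\label{l:entrance}
The edges of an entrance lie alternately in $M'$ and $F'$, beginning with $M'$.
All its vertices except the last two are on free cycles. The last two are in $Y$,
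and only the last is in $N_3$.
\end{lem}
\begin{proof}
By symmetry, consider an $A$-entrance to $h$, with underlying route $R$. The edge
$h\vp(h)$ leaves $N_3$. It is thus an end edge of a path of $\calP$, and this
path continues with the edge of $M$ at $\vp(h)$. So $\vp(h)\vp^2(h)$ leaves $Y$.
It is an end edge of a path of $\calQ$, and that path continues with the edge of
$M$ at $\vp^2(h)$. Hence
$$h\vp(h)\in F',\qquad \vp(h)\vp^2(h)\in M',\qquad
\vp^2(h)\vp^3(h)\in F'\setminus E(W).$$

It remains to show that $R$ avoids $W$. Suppose $y\in R\cap W$. Since $R$ avoids
$Z_3$, by \eqref{e:W} the vertex $y$ is joined in $W$ to a link by a path of
length at most $c_3$. By (N3) this link is incident with $h$. So $W$ contains a
path from $y$ to $h$ of length at most $7\ell$. By girth, this path is a part of
the entrance. It therefore contains $\vp^2(h)\vp^3(h)$, a contradiction.
\end{proof}

The second postponed lemma colours the free cycles.

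\begin{lem}\label{l:colour}
The colouring of $Y$ extends to a colouring of $V(G)$ for which the set $E_0$ of
monochromatic edges of $F'$ has the following properties.
\begin{enumerate}
\item $E_0$ is a matching with at most $n/L$ edges, and half of them have each
colour.
\item Each end $x$ of an edge of $E_0$ is open, and if $x$ has colour $\kappa$,
then its five $\kappa$-entrances are properly coloured.
\item For distinct ends $x,x'$, these entrances from $x$ are disjoint from those
from $x'$, and they lead to different hubs.
\end{enumerate}
\end{lem}

\subsection{Proving Theorem~\ref{t:main}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take the colouring from Lemma~\ref{l:colour}. The ends of the edges of $E_0$ have
pairwise disjoint sets of five hubs, and there are equally many ends of each
colour. By Lemma~\ref{l:basic}(3), there are disjoint directed paths
$h_0\to\dots\to h_q$ from the sets of the ends coloured $A$ to the sets of the
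ends coloured $B$, using each set once.

Replace each such path by the $A$-entrance to $h_0$, then the links and the
intermediate hub edges, then the reversed $B$-entrance to $h_q^-$. By
Lemmas~\ref{l:entrance} and~\ref{l:colour} and by (N1), we obtain vertex-disjoint,
properly coloured paths. They pair up the ends of the edges of $E_0$. Their edges
lie alternately in $M'$ and $F'$, and both end edges of each are in $M'$.

Let $F''$ be the symmetric difference of $F'\setminus E_0$ with these paths. Then
$F''$ is a $2$-factor and all its edges are bichromatic. Its cycles are even, so
$E(G)\setminus F''$ is a colour class of a $3$-edge-colouring.

Every edge of $F\triangle F''$ is in $W$, in $E_0$, or on one of $2|E_0|$
entrances. Since $P$ is doubly stochastic, $|S|\le n\max_vp_j(v,S)$ for every set
$S$ and every $j$. So \eqref{e:W} and Lemma~\ref{l:basic}(2) give
$|V(W)|\le3\cdot2^{-d}n$. Altogether
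$|F\triangle F''|\le5\cdot2^{-d}n+15\ell n/L\le\theta n$.
\end{proof}

\section{Proof of Lemma~\ref{l:network}}\label{s:network}

Fix a level and an obstacle $(Z,Z^+)$, and let $I=\{-4,-1,0,3\}$. Let $J$ be a
binomial variable with parameters $4\ell$ and $1/2$, conditioned on
$\ell\le J\le3\ell$. The \emph{random route} from $v$ is
$X_0X_0^*\cdots X_JX_J^*$, where $J$ is independent of the walk. Let $q(v,S)$ be
the probability that it ends in $S$. A route and its reverse have the same
probability, so $q$ is symmetric and doubly stochastic.

\begin{cla}\label{c:mix}
For all $S,T\subseteq V(G)$,
$$\sum_{v\in S}q(v,T)\le|S||T|/n+2^{-4D}\sqrt{|S||T|}.$$
\end{cla}
\begin{proof}
Let $f:V(G)\to\mathbb R$ have sum zero, and put $f^*(v)=f(v^*)$. If $\mathbf A$
is the adjacency matrix of $G$, then
$$2\langle f,Pf\rangle=\langle f^*,\mathbf Af\rangle-\|f\|^2\le(2-\eps)\|f\|^2.$$
Also $\|Pf\|\le\|f\|$. Hence $\|(f+Pf)/2\|^2\le(1-\eps/4)\|f\|^2$.

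By Hoeffding's inequality, the conditioning on $J$ discards probability at most
$2e^{-\ell/2}$. So the operator $\mathbb E[P^J]$ differs in norm by at most
$4e^{-\ell/2}$ from $((\mathrm{Id}+P)/2)^{4\ell}$. On functions of sum zero its
norm is therefore at most $(1-\eps/4)^{2\ell}+4e^{-\ell/2}\le2^{-4D}$. Apply this
to the indicator functions of $S$ and $\{v^*:v\in T\}$.
\end{proof}

We first choose the hubs. Mark each vertex independently with probability
$2^{-2D}$. Let $H$ consist of the marked vertices outside $B_1(Z^+)$ that have no
other marked vertex within distance $D$. By girth, all vertices outside
$B_1(Z^+)$ belong to $H$ with the same probability $\delta$, and
$2^{-2D-1}\le\delta\le2^{-2D}$.

\begin{cla}\label{c:hubs}
The marks can be chosen so that the following hold for every vertex $v$.
\begin{enumerate}
\item $p_j(v,B_t(H))\le8\cdot2^t\delta$ whenever $\ell/2\le j\le3\ell$ and
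$0\le t\le10\rho$.
\item $q(v,H)\le1.01\delta$.
\item If $v\notin Z^+$ and $i\in I$, then with probability at least $0.95\delta$
the random route from $v$ avoids $Z$ and ends in $\vp^i(H)$.
\end{enumerate}
\end{cla}
\begin{proof}
Each statement follows from an estimate on a sum $\sum_{w\in H}a_w$.
\begin{itemize}
\item For (1), take $a_w=p_j(v,B_t(w))$. The mean is at most $6\cdot2^t\delta$.
\item For (2), take $a_w=q(v,w)$. The mean is at most $\delta$.
\item For (3), let $a_w$ be the probability that the route avoids $Z$ and ends at
$\vp^i(w)$. By (O1) and (O2), the mean is at least $0.98\delta$.
\end{itemize}
It suffices that no sum deviates from its mean by more than $\delta/100$.

In all cases $a_w\le3\cdot2^{10\rho-\ell/2}$ and $\sum_wa_w\le6\cdot2^{10\rho}$.
Changing the mark at $u$ changes the sum by at most
$b_u=\sum_{w\in B_D(u)}a_w$, and
$$\sum_ub_u^2\le\max_ub_u\cdot\sum_ub_u\le2^{3D-\ell/2}.$$
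As $\ell\ge100D$, the bounded differences inequality (see~\cite{AS}) shows that
the deviation has probability at most $\exp(-2^{\ell/4})$. Each sum depends only
on marks in $B_{7\ell}(v)$, so it shares variables with $2^{O(\ell)}$ others. The
symmetric Local Lemma applies.
\end{proof}

Fix such a set $H$. It is nonempty by (3), since $Z^+\ne V(G)$ by (O1). Summing
(2) over $v$ gives $|H|\le1.01\delta n$.

If a route starts at an end of a hub edge, call that hub its \emph{initial hub}.
For $t\in\{c,\rho\}$, a route ending at $\vp^i(h)$, where $h\in H$ and $i\in I$,
is \emph{$t$-clear} if it avoids $Z$ and is at distance more than $10t$ from all
hubs other than $h$ and its initial hub, if it has one.

\begin{cla}\label{c:clear}
Let $t\in\{c,\rho\}$ and $i\in I$. Suppose that $v\notin Z^+$, and that $v$ is
either an end of a hub edge or at distance more than $100t$ from $H$. Then with
probability at least $0.9\delta$ the random route from $v$ ends in $\vp^i(H)$ and
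is $t$-clear.
\end{cla}
\begin{proof}
Let $H'$ be $H$ without the initial hub. In both cases $v$ is at distance more
than $100t$ from $H'$. Fix $J$ and $j\le J$. We bound the probability that the
route ends at $\vp^i(h)$ for some hub $h$, and that $X_j$ or $X_j^*$ is within
distance $10t$ of a hub $h'\in H'\setminus\{h\}$.

Suppose $j\le J/2$. The route cannot reach $B_{10t}(H')$ unless $j\ge45t$. So
Lemma~\ref{l:hit} with $a=D/5$ gives $p_j(v,B_{10t}(H'))\le3\cdot2^{-35t}$. Given
$X_j$, the route ends in $B_4(H)$ with probability at most $128\delta$, by
Claim~\ref{c:hubs}(1).

Suppose $j>J/2$. Then $p_j(v,B_{10t}(H))\le8\cdot2^{10t}\delta$. To get from near
$h'$ to $\vp^i(h)$ the route needs at least $D/5$ further steps. By
Lemma~\ref{l:hit}, it then ends in $\vp^i(H)$ with conditional probability at
most $2^{-D/5}$.

Summed over $j$, these bounds give less than $\delta/100$. The claim follows from
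Claim~\ref{c:hubs}(3).
\end{proof}

We now choose the links. Let $K=d^2$. Each hub $h$ makes $K$ \emph{out-requests}
and $K$ \emph{in-requests}. An out-request chooses a random route from $h$,
conditioned on ending in $\vp^{-1}(H)$ and being $\rho$-clear. An in-request
chooses a random route from $h^-$, conditioned on ending in $H$ and being
$\rho$-clear, and reverses it. All choices are independent, and the chosen routes
are the links. By Claim~\ref{c:clear}, the conditioning multiplies probabilities
by at most $1/(0.9\delta)$.

\begin{cla}\label{c:load}\
\begin{enumerate}
\item Let $R$ be a $t$-clear route with at most $3\ell$ steps, and let $H_0$
consist of its final hub and its initial hub, if any. The expected number of
links that are within distance $t$ of $R$ and are not incident with a hub of
$H_0$ is at most $2^{-t}$.
\item Let $R_0$ be a route with $d$ steps starting at an end $x$ of a hub edge.
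The expected number of links that have $x$ as an end and begin there with $R_0$
is at most $36K2^{-d}$.
\end{enumerate}
\end{cla}
\begin{proof}
(1) Let $w\in B_t(R)$. Then $w$ is at distance more than $9t$ from
$H\setminus H_0$. A link with $J$ steps that contains $w$ is the union of a route
with $j$ steps and a route with $J-j$ steps, which start at $w$ and $w^*$ in some
order and share the edge $ww^*$. One of them must end in $H\setminus H_0$ and the
other in $\vp^{-1}(H\setminus H_0)$.

One of $j$ and $J-j$ is at least $\ell/2$. The corresponding route ends as
required with probability at most $16\delta$, by Claim~\ref{c:hubs}(1). The other
route needs at least $4t$ steps to do so, and its probability is at most
$2^{-4t}$ by Lemma~\ref{l:hit}. Hence the expected number of relevant links
through $w$ is at most
$$\frac{2K}{0.9\delta}\cdot2(3\ell+1)\cdot16\delta\cdot2^{-4t}\le2^{-3t}.$$
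Now sum over the at most $3(6\ell+2)2^t$ vertices of $B_t(R)$.

(2) By Claim~\ref{c:hubs}(1), the random route from $x$ begins with $R_0$ and
ends in $B_1(H)$ with probability at most $2^{-d}\cdot16\delta$. So the requests
that start at $x$ contribute at most $18K2^{-d}$. By reversal, the same bound
holds for the total contribution of the requests whose routes end at $x$.
\end{proof}

We apply Lemma~\ref{l:lll}, with the requests as variables, to three kinds of
events. In each case we show that the weighted sum at any one request tends to
zero as $d\to\infty$.

\smallskip
\emph{Conflicts.} For two requests, consider the event that their links have no
common hub and are within distance $\rho$, or have a common end and begin there
with the same route of $d$ steps. Condition on the link of one request and apply
Claim~\ref{c:load}. The sum of the probabilities of the events involving that
request is at most $2^{-\rho}+72K2^{-d}$. If no conflict occurs, then (N1) holds.

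\smallskip
\emph{Sets that do not expand.} Let $\Gamma$ be the graph on $H$ in which hubs at
distance at most $7\ell$ are adjacent. Its maximum degree is at most
$\Delta=3\cdot2^{7\ell}$. Let $X\subseteq X'\subseteq H$, where $X'$ is connected
in $\Gamma$, $|X|\le|H|/2$ and $|X'|\le\frac54|X|$. Consider the event that all
out-requests of hubs in $X$ lead to hubs in $X'$. By Claim~\ref{c:mix}, the
average over $h\in X$ of the probability that a given out-request of $h$ does so
is at most
$$\frac{|X'|/n+2^{1-4D}}{0.9\delta}\le
\frac{\frac58\cdot1.01\delta+2^{1-4D}}{0.9\delta}\le\frac34.$$
By the inequality of arithmetic and geometric means, the event has probability at
most $(3/4)^{K|X|}$. It depends on $K|X|$ requests.

A given hub lies in at most $(e\Delta)^y$ connected sets $X'$ of size $y$, and
each has at most $2^y$ subsets $X$. The weighted sum is thus at most
$$\sum_{y\ge1}(2e\Delta)^y\,0.825^{\,0.8Ky},$$
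which tends to zero because $K=d^2$ and $\ell=O(d)$. We include the analogous
events for in-requests.

If none of these events occurs, then (N2) holds. Indeed, suppose that $X$
violates it for out-neighbours, and let $X'$ consist of $X$ and its
out-neighbours. Some component of $\Gamma[X']$, together with its intersection
with $X$, is then a pair of the above kind, and its event occurs.

\smallskip
\emph{Spoiled routes.} Let $i\in I$, and let $v\notin Z^+$ be at distance more
than $100c$ from $H$. The $c$-clear routes from $v$ to $\vp^i(H)$ have total
probability at least $0.9\delta$. Those with a given initial route of $d$ steps
have probability at most $2^{-d}\cdot128\delta$. So we can fix, before choosing
the links, a family $\calR(v,i)$ of $d$ such routes whose initial routes of $d$
steps are distinct. By girth they lead to distinct hubs.

Say that a link \emph{spoils} $R\in\calR(v,i)$ if it is at distance more than
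$100c$ from $v$, is within distance $c$ of $R$, and is not incident with the hub
of $R$. A link spoils at most one route of $\calR(v,i)$. Otherwise, by girth, it
would pass through the vertex where two of them separate, and this vertex is
within distance $2d$ of $v$. By Claim~\ref{c:load}(1), the expected number of
links that spoil a route of $\calR(v,i)$ is at most $d2^{-c}$.

For each $(v,i)$ and each set of $d-4$ requests, consider the event that each of
their links spoils a route of $\calR(v,i)$. A given request can take part only
for vertices $v$ within distance $13\ell$ of its hub. The weighted sum is
therefore at most
$$12\cdot2^{13\ell}\cdot1.1^d\,(d2^{-c})^{d-5},$$
which tends to zero because $c\ge1000d$ and $\ell=O(d)$. If none of these events
occurs, then every family $\calR(v,i)$ has at least five unspoiled routes. When
$v\notin B_{100c}(N)$, these are the routes required in (N3).

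\smallskip
By Lemma~\ref{l:lll}, some choice of links avoids all three kinds of events. The
links are clear, so $N$ avoids $Z$. This proves Lemma~\ref{l:network}.\qed

\section{Proof of Lemma~\ref{l:colour}}\label{s:colour}

Let $\ell=\ell_3$, $U=2^{21\ell}$ and $T=2^{40\ell}$. Partition the vertices of
each free cycle into paths with between $L$ and $2L$ vertices, called
\emph{blocks}. The edges of $F'$ between consecutive blocks are \emph{joints}.

A \emph{site} is a path of three consecutive open vertices. By
Lemma~\ref{l:open}, we can fix $UT$ sites in each block that are at distance at
least $100\ell$ from one another and from the ends of the block. Group them into
$U$ runs of $T$ consecutive sites. The subpath spanned by a run is a
\emph{window}.

Independently and uniformly, choose one \emph{active} window in each block, and
one of the two proper colourings of the ends of each joint. Deleting the active
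windows cuts the free cycles into \emph{segments}. Each segment contains one
joint and has at most $4L$ vertices. Colour it properly, in agreement with its
joint.

Fix a block $b$, and call its two ends left and right. Let $S=x_1x_2x_3$ be a
site in its active window, listed from left to right, and let $\kappa\in\{A,B\}$.
If the colouring of the left segment is continued properly along $b$, exactly one
of $x_1,x_2$ receives colour $\kappa$, say $x_s$. Put $e(S,\kappa)=x_sx_{s+1}$.
We call $S$ \emph{$\kappa$-good} if
\begin{itemize}
\item[(i)] no active window of another block meets $B_{20\ell}(S)$, and
\item[(ii)] the ten $\kappa$-entrances from the ends of $e(S,\kappa)$ are
properly coloured once both these ends are given colour $\kappa$.
\end{itemize}
An entrance from $S$ leaves $b$ along an edge of $M'$ and, by girth, does not
return. So when (i) holds, all its vertices except the first are already
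coloured, and (ii) makes sense.

\begin{cla}\label{c:good}
The probability that the active window of $b$ has no $\kappa$-good site is at
most $\exp(-2^{9\ell})$.
\end{cla}
\begin{proof}
Condition on the active window of $b$ and on the colourings of its two joints.
This determines the edges $e(S,\kappa)$.

A vertex outside $b$ lies in an active window with probability at most $1/U$. So
each site satisfies (i) with probability at least $1-9\cdot2^{20\ell}/U\ge1/2$.
No other block meets $B_{20\ell}(S)$ for two different sites $S$ of $b$, since by
girth it would contain a vertex of $b$ between them. Hence the events (i) for the
$T$ sites are independent.

Now condition on all the active windows. Take the union of $b$ and the relevant
entrances from the sites that satisfy (i). This is a tree. By
Lemma~\ref{l:entrance}, each vertex of these entrances, other than the first and
the last two, lies on an edge of a free cycle that belongs to the entrance.
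Consider the components formed by these free edges. Condition (ii) prescribes a
proper colouring of each such component. It asks for nothing else, because the
last two vertices of each entrance already have the right colours.

Each component lies in one segment. Different components lie in different
segments, and none lies in a segment that meets $b$. Otherwise a path in the
segment and a path in the tree through an edge of $M'$ would form a short cycle.
So the prescriptions are met independently, each with probability $1/2$.

A site gives rise to at most $10(3\ell+1)$ components. It follows that the
required probability is at most
$$(1-2^{-30\ell-11})^T\le\exp(-2^{9\ell}).\qedhere$$
\end{proof}

The event in Claim~\ref{c:good} depends only on the windows and joints of the
blocks that meet $B_{20\ell}(b)$. There are at most
$6L\cdot2^{20\ell}=2^{O(\ell)}$ such blocks, and being within distance $20\ell$
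is a symmetric relation on blocks. So each event shares variables with
$2^{O(\ell)}$ others. By the symmetric Local Lemma, we can make the choices so
that every active window has an $A$-good site and a $B$-good site.

It remains to colour the active windows. If the colourings of the segments on the
two sides of an active window extend to a proper colouring across it, use that
extension. Otherwise call its block \emph{defective}. The number of defective
blocks on a free cycle has the parity of the length of the cycle. Both $n$ and
$|V(Y)|$ are even, so the total number of defective blocks is even.

Assign $\kappa=A$ to half of the defective blocks and $\kappa=B$ to the others.
In each, choose a $\kappa$-good site $S$, and extend the colourings from both
sides up to the edge $e(S,\kappa)$. Both ends of this edge receive colour
$\kappa$. These edges form $E_0$, and (1) and (2) hold.

For (3), the entrances from the two ends of one edge of $E_0$ form paths together
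with that edge. Hence they are disjoint and end far apart. Sites chosen in
different blocks are at distance more than $20\ell$ by (i), while entrances have
length at most $6\ell+4$. So their entrances are also disjoint and lead to
different hubs. This proves Lemma~\ref{l:colour}.\qed

\section{Proof of Theorem~\ref{t:count}}\label{s:count}

We need to know that nearly perfect matchings are close to perfect ones. The
argument with short augmenting paths is standard; see~\cite{LN,ACFK}.

\begin{lem}\label{l:complete}
For all $\eps,\theta>0$ there are $\eta>0$ and $g$ with the following property.
In a cubic $\eps$-expander with $n$ vertices and girth at least $g$, every
matching $M_0$ that misses at most $\eta n$ vertices differs from some perfect
matching in at most $\theta n$ edges.
\end{lem}
\begin{proof}
Assume $\theta\le1$, and lift $M_0$ to the bipartite double cover of $G$. By
Tanner's bound~\cite{Tanner}, a set $S$ of at most $n/2$ vertices on one side has
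at least $18|S|/(9+(3-\eps)^2)$ neighbours. The factor here exceeds $1$.

Suppose a matching of the cover misses $k\ge1$ vertices on each side. Grow
alternating search trees from the missed vertices of one side. Within
$O(\log(2n/k))$ rounds they find an augmenting path or contain more than half of
that side. The same holds for the other side. Since more than $n/2$ vertices on
one side have more than $n/2$ neighbours, there is an augmenting path of length
$O(\log(2n/k))$. Summing over $k\le\eta n$, we reach a perfect matching of the
cover after changing $O(\eta\log(2/\eta))n$ edges.

Projecting to $G$ gives weights $y'\ge0$ on the edges that sum to $1$ at each
vertex. For small $\eta$, their total on $M_0$ is at least $n/2-\theta n/4$. Put
$y=(1-\theta/2)y'+\theta/6$. These weights also sum to $1$ at each vertex.

Let $S$ be an odd set with $|S|\le n/2$. If $S$ induces a forest, one class of
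its bipartition is larger than the other, so the edges leaving $S$ have weight at
least $1$. Otherwise $|S|\ge g$, and their weight is at least
$(\eps g/2)(\theta/6)$, which is at least $1$ for large $g$. By Edmonds'
description of the perfect matching polytope~\cite{Edmonds}, $y$ is a convex
combination of perfect matchings. One of them shares at least $n/2-\theta n/2$
edges with $M_0$.
\end{proof}

For $t>0$, let $\Phi_G(t)=\sum_{M_0}t^{\,n-2|M_0|}$, the sum being over all
matchings of $G$. We use the following known result
\cite{Godsil,McKay,ACFK}. Along any sequence of cubic graphs whose girth tends to
infinity,
\begin{equation}\label{e:tree}
\frac1n\log\Phi_G(t)\longrightarrow\frac12\int\log(t^2+x^2)\,d\mu(x),
\end{equation}
where $\mu$ is the spectral measure of the infinite cubic tree, and
$\int\log|x|\,d\mu(x)=\frac12\log\frac43$.

\begin{proof}[Proof of Theorem~\ref{t:count}]
Consider a sequence of cubic $\eps$-expanders whose girth $g$ tends to infinity.
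It suffices to prove that $\frac1n\log\col(G)\to\frac12\log\frac43$.

A colouring is determined by its first colour class and by one of two choices on
each of at most $n/g$ remaining cycles. Hence
$\col(G)\le2^{n/g}m(G)\le2^{n/g}\Phi_G(t)$. Applying \eqref{e:tree} and then
letting $t\to0$ gives the upper bound.

For the lower bound, fix a small $\theta>0$, take $\eta$ from
Lemma~\ref{l:complete}, and let $t=2^{-2/\eta}$. The matchings that miss more
than $\eta n$ vertices contribute at most $2^{3n/2}t^{\eta n}\le1$ to
$\Phi_G(t)$. By \eqref{e:tree}, at least $(4/3)^{n/2}e^{-o(n)}$ matchings
therefore miss at most $\eta n$ vertices.

By Lemma~\ref{l:complete} and Theorem~\ref{t:main}, each of them differs in at
most $2\theta n$ edges from a colour class of some $3$-edge-colouring. Only
$\exp(O(\theta\log(1/\theta))n)$ edge sets are this close to a given colour
class. Letting $\theta\to0$ completes the proof.
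\end{proof}

\section{Concluding remarks}

\subsection{Cayley graphs}

It is a long-standing conjecture that no cubic Cayley graph is a snark;
see~\cite{NS}. For Cayley graphs the lower spectral gap need not be assumed. For
every $h>0$ there is $\eps>0$ such that every non-bipartite cubic Cayley graph
with Cheeger constant at least $h$ is an $\eps$-expander~\cite{BGGT,Biswas}.
Bipartite cubic graphs are $3$-edge-colourable by K\H{o}nig's theorem, so
Theorem~\ref{t:count} has the following consequence.

\begin{cor}
For every $h>0$ there is $g$ such that every cubic Cayley graph with Cheeger
constant at least $h$ and girth at least $g$ is $3$-edge-colourable.
\end{cor}

\subsection{Weaker hypotheses}

The girth required by the proof is very large, and we have not tried to reduce
it. For general cubic graphs we need the gap at both ends of the spectrum. The
lower gap enters in Claim~\ref{c:mix}: in a nearly bipartite graph, the
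alternating walk rarely moves between the two sides.

The proof of Theorem~\ref{t:main} uses expansion only through
Lemma~\ref{l:network}. A substitute for that lemma that assumes only large cyclic
edge-connectivity would prove the Jaeger--Swart conjecture with $7$ replaced by a
large constant. The linking property in Lemma~\ref{l:basic}(3) would have to be
weakened, because the number of disjoint paths across a small cut is bounded. We
do not know how to do this.

\begin{thebibliography}{99}

\bibitem{ACFK} M.~Ab\'ert, P.~Csikv\'ari, P.~E. Frenkel and G.~Kun, Matchings in
Benjamini--Schramm convergent graph sequences, \emph{Trans. Amer. Math. Soc.} 368
(2016), 4197--4218.

\bibitem{AS} N.~Alon and J.~H. Spencer, \emph{The Probabilistic Method}, 4th ed.,
Wiley, 2016.

\bibitem{Biswas} A.~Biswas, On a Cheeger type inequality in Cayley graphs of
finite groups, \emph{European J. Combin.} 81 (2019), 298--308.

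\bibitem{BGGT} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, Expansion in
finite simple groups of Lie type, \emph{J. Eur. Math. Soc.} 17 (2015),
1367--1434.

\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy
and B.~Sudakov, Hamiltonicity of expanders: optimal bounds and applications,
arXiv:2402.06603.

\bibitem{Edmonds} J.~Edmonds, Maximum matching and a polyhedron with
$0,1$-vertices, \emph{J. Res. Nat. Bur. Standards} 69B (1965), 125--130.

\bibitem{EKKKN} L.~Esperet, F.~Kardo\v{s}, A.~D. King, D.~Kr\'al' and S.~Norine,
Exponentially many perfect matchings in cubic graphs, \emph{Adv. Math.} 227
(2011), 1646--1664.

\bibitem{FJ} A.~Ferber and V.~Jain, 1-factorizations of pseudorandom graphs,
\emph{Random Structures Algorithms} 57 (2020), 259--278.

\bibitem{FM} A.~M. Frieze and M.~Molloy, Splitting an expander graph, \emph{J.
Algorithms} 33 (1999), 166--172.

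\bibitem{Godsil} C.~D. Godsil, Matchings and walks in graphs, \emph{J. Graph
Theory} 5 (1981), 285--297.

\bibitem{JS} F.~Jaeger and T.~Swart, Conjectures 1 and 2, in \emph{Combinatorics
79}, Ann. Discrete Math. 9 (1980), 305.

\bibitem{KKS} T.~Kaiser, D.~Kr\'al' and R.~\v{S}krekovski, A revival of the girth
conjecture, \emph{J. Combin. Theory Ser. B} 92 (2004), 41--53.

\bibitem{Kochol} M.~Kochol, Snarks without small cycles, \emph{J. Combin. Theory
Ser. B} 67 (1996), 34--47.

\bibitem{LN} R.~Lyons and F.~Nazarov, Perfect matchings as IID factors on
non-amenable groups, \emph{European J. Combin.} 32 (2011), 1115--1125.

\bibitem{McKay} B.~D. McKay, The expected eigenvalue distribution of a large
regular graph, \emph{Linear Algebra Appl.} 40 (1981), 203--216.

\bibitem{MRRW} M.~Molloy, H.~Robalewska, R.~W. Robinson and N.~C. Wormald,
1-factorizations of random regular graphs, \emph{Random Structures Algorithms} 10
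(1997), 305--321.

\bibitem{NS} R.~Nedela and M.~\v{S}koviera, Cayley snarks and almost simple
groups, \emph{Combinatorica} 21 (2001), 583--590.

\bibitem{RW} R.~W. Robinson and N.~C. Wormald, Almost all cubic graphs are
Hamiltonian, \emph{Random Structures Algorithms} 3 (1992), 117--125.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, A Dirac-type theorem
for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.

\bibitem{Schrijver} A.~Schrijver, Counting 1-factors in regular bipartite graphs,
\emph{J. Combin. Theory Ser. B} 72 (1998), 122--135.

\bibitem{Tanner} R.~M. Tanner, Explicit concentrators from generalized $N$-gons,
\emph{SIAM J. Algebraic Discrete Methods} 5 (1984), 287--293.

\bibitem{Voorhoeve} M.~Voorhoeve, A lower bound for the permanents of certain
$(0,1)$-matrices, \emph{Indag. Math.} 41 (1979), 83--86.

\bibitem{Zerafa} J.~P. Zerafa, A tris of perfect matchings in bridgeless
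claw-free cubic graphs, arXiv:2609.28118.

\end{thebibliography}

\end{document}
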